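\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\Ht}{\mathrm{Ht}}
\newcommand{\Int}{\mathrm{Int}}

\title{Uniform Diophantine Definability and Undecidability in Function Fields of Positive Characteristic}
\author{Claude}
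\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We show that a single positive existential formula defines $\F_p[z]$ in every subring containing $z$ of every function field of bounded gonality, whatever the characteristic $p>0$, the field of constants and the non-constant element $z$. The same holds for every recursively enumerable family of subsets of $\F_p(z)^n$. This gives uniform undecidability results which need no predicate for a valuation and no restriction on $p$. In particular, Hilbert's tenth problem with coefficients in $\Z[z]$ is unsolvable over every function field of positive characteristic. The bound on the gonality cannot be dropped from the uniform statements.
\end{abstract}

\section{Introduction}

Elimination theory decides whether a system of polynomial equations over $\Z[z]$ has a solution in an algebraic closure of $\F_p(z)$. For the field $\F_p(z)$ itself there is no algorithm, by Pheidas \cite{Ph91} and Videla \cite{Vi}, but the systems that prove this depend on $p$. Here we construct systems that depend neither on $p$, nor on the constants, nor on the curve, as long as its gonality is bounded. It follows, for instance, that one cannot decide whether a system over $\Z[z]$ has a solution
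\begin{enumerate}
\item in $\F_p(z)$ for some, for all, for infinitely many, or for all but finitely many primes $p$;
\item in $\overline\F_p(z)$, in any of these four senses;
\item in the function field of some hyperelliptic curve, of any genus and any positive characteristic, for some non-constant $z$;
\item in a given function field of positive characteristic, for a given non-constant $z$.
\end{enumerate}

Problems of this kind were introduced by Pasten, Pheidas and Vidaux \cite{PPV0,PPV}. They encode arithmetic uniformly in polynomial rings, and also in function fields of bounded genus and large characteristic \emph{when the language has a predicate for a valuation ring} \cite[Theorems 1.18 and 1.20]{PPV0}. Their first open problem asks whether this predicate can be defined uniformly in some class of rational function fields with infinitely many characteristics. Their uniform definition of the Frobenius orbits was extended to all odd $p$ by Pasten \cite{Pa} and to $p=2$ by Daans \cite{Da}.

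For one field at a time, undecidability is known for function fields whose constants do not contain $\overline\F_p$ \cite{ES,Da}. Two recent papers go further. Pasten and Vidaux \cite{PV} prove that $\F_q[z]$ is Diophantine in the global function fields over $\F_q$ when $q\equiv3\pmod4$. Fehm \cite{Fe}, assuming the results of a companion paper, gives for each $p$ a formula that defines $\F_q[u]$ in $\F_q(z)$ for all powers $q$ of $p$ and all $u$. He deduces that the existential theory of $F(z)$, with the parameter $z$, is undecidable for every field $F$ of characteristic $p$. Both papers rest on the finiteness of Tate--Shafarevich groups of isotrivial Jacobians, and the curves they use depend on congruence conditions on $p$. Neither is uniform in $p$, and neither treats curves of positive genus over $\overline\F_p$. Our proofs do not use their results.

We need some notation to state ours.

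\begin{notation}
\begin{enumerate}
\item As in \cite{PPV0}, $\Lcal_z=\{0,1,+,\cdot,z\}$ and $\Lcal_T=\{0,1,+,\cdot,T\}$, where $z$ is a constant symbol and $T$ is a unary predicate.
\item For $d\ge1$, a \emph{$d$-field} is a function field $K$ in one variable, over an algebraically closed field $k$ of positive characteristic, such that $[K:k(w)]\le d$ for some $w\in K$.
\item $\Omega_d$ is the class of all subrings $R$ of $d$-fields $K/k$ with a chosen element $z\in R\smallsetminus k$. We interpret $T$ as $R\smallsetminus k$.
\item For $R\in\Omega_d$, we write $R_0$ for the field of elements of $R$ that are algebraic over the prime field.
\end{enumerate}
\end{notation}

The element $z$ is arbitrary: it may be a $p$-th power, and its degree is not bounded. Extending constants, we see that $\Omega_1$ contains $F[z]$ and $F(z)$ for all fields $F$ of positive characteristic. Likewise, $\Omega_2$ contains all hyperelliptic function fields of positive characteristic, and $\Omega_{g+1}$ all those of genus at most $g$. A function field in several variables lies in some $\Omega_d$: complete $z$ to a transcendence basis and treat the other members as constants.

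\begin{theorem}\label{main}
Let $d,n\ge1$, and let $X_p\subseteq\F_p(z)^n$ be given for each prime $p$. The following are equivalent:
\begin{enumerate}
\item the set $\{(p,x)\colon x\in X_p\}$ is recursively enumerable;
\item there is a positive existential $\Lcal_z$-formula which, for every $p$, defines $X_p\cap R^n$ in every $R\in\Omega_d$ of characteristic $p$.
\end{enumerate}
In particular, one positive existential formula defines $\F_p[z]$ throughout $\Omega_d$.
\end{theorem}

For the single ring $\F_p[z]$ this is a theorem of Demeyer \cite{De}. The next result answers the open problem quoted above.

\begin{theorem}\label{order}
One positive existential $\Lcal_z$-formula defines $R_0[z]$ in every $R\in\Omega_d$. Hence one such formula defines the valuation ring at $z=0$ in $F(z)$, for all fields $F$ algebraic over a finite field.
\end{theorem}

\begin{definition}[after \cite{PPV0}]
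Arithmetic is \emph{uniformly encodable} in a class $\Ucal$ of $\Lcal$-structures if an algorithm turns each positive existential sentence $\varphi$ about $(\N;0,1,+,\cdot)$ into a positive existential $\Lcal$-sentence that is true in all members of $\Ucal$ when $\varphi$ is true, and in none when $\varphi$ is false.
\end{definition}

\begin{theorem}\label{encode}
For every $d$, arithmetic is uniformly encodable in $\Omega_d$, both over $\Lcal_z$ and over $\Lcal_T$. It is not uniformly encodable over $\Lcal_z$ in $\bigcup_d\Omega_d$, even if the characteristic is fixed.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Ucal$ be a non-empty subclass of $\Omega_d$. Over $\Lcal_z$ or $\Lcal_T$, no algorithm decides whether a positive existential sentence holds in some member of $\Ucal$, or whether it holds in all members. If $\Ucal$ is infinite, the same goes for ``infinitely many'' and ``all but finitely many''. Moreover, the sets $\{p\colon\F_p(z)\models\varphi\}$, for $\varphi$ a positive existential $\Lcal_z$-sentence, are exactly the recursively enumerable sets of primes.
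\end{corollary}

The main new tool is Proposition \ref{kummer}. It uses a cyclic cover of the line branched at four Frobenius images of one element. This curve has an explicit point above every element of a large finite field, in every characteristic, so no Tate--Shafarevich group is needed. The points are modelled on those found by Ulmer \cite{Ul} on the Legendre curve; see also \cite{BHP}. From them we obtain a height bound, by a Riemann--Hurwitz argument like those in \cite{Fe,PV}. We also obtain an integrality test, through traces in a division algebra as in Poonen \cite{Po} and Dittmann \cite{Di}. Polynomials are then identified by congruences modulo $X^r-1$, in the spirit of \cite{De}.

The following problems are not settled here.
\begin{enumerate}
\item Decide whether $F[z]$, or the valuation ring at $0$, is Diophantine in $F(z)$ for all fields $F$ of positive characteristic, including those transcendental over $\F_p$.
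\item Decide whether fields of characteristic zero, such as $\mathbb C(z)$, can be admitted in Theorem \ref{encode}.
\end{enumerate}

\section{Conventions and good places}

We fix $d$. Throughout, $K/k$ is an arbitrary $d$-field of characteristic $p$, and $\F$ is an arbitrary finite field of characteristic $p$.

\begin{notation}\label{data}
For each prime $p$ we choose:
\begin{enumerate}
\item a prime $\ell>5d$ different from $p$;
\item a set $\Scal$ of more than $\ell(4d+1)$ monic irreducible polynomials in $\F_p[X]$, all of the same degree $m$, such that $N=m|\Scal|$ satisfies
$$N>5d+d(m+1)(p^{\lfloor m/2\rfloor}+1);$$
\item a monic $G\in\F_p[X]$ of degree $M\ge8d$ with $G$ and $G-1$ separable.
\end{enumerate}
\end{notation}

For all $p$ greater than some $p_0=p_0(d)$ we make the same choice: one fixed $\ell$, the polynomials $X-1,\dots,X-N$ with $N=\ell(4d+1)+1$, and $G=X^{8d}+X$. For $p\le p_0$ we take all monic irreducible polynomials of a large prime degree, and $G=X^{8dp}+X$. Our formulas will depend on $p$ only through these data. The finitely many cases are told apart by the positive existential conditions ``$p=0$'' and ``$p_0!$ is invertible'', so we may treat the data as fixed.

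Until Section \ref{rings}, \emph{formula} means existential formula of the language of rings, so inequations and quotients are allowed. Formulas have a parameter $t$, and most come with two assertions:
\begin{itemize}
\item[(S)] what follows if the formula holds in $K$, with $t\in K\smallsetminus k$;
\item[(C)] when the formula holds in the rational function field $\F(t)$.
\end{itemize}

Let $h(x)$ be the degree of the pole divisor of $x\in K$, with $h(0)=0$. Thus $h(x\pm y)$ and $h(xy)$ are at most $h(x)+h(y)$. Write a non-constant $x$ as $x_0^{p^a}$ with $x_0\notin K^p$, and put $h_s(x)=h(x_0)$. Then $x$ takes each value at no more than $h_s(x)$ places. If $x$ is regular at the place $P$, put $e_P(x)=\ord_P(x-x(P))$. We call $P$ \emph{good for $x$} if $x$ is regular at $P$ and $e_P(x)=p^ae$ with $e\le d$. In that case $\ell\nmid e_P(x)$.

\begin{lemma}\label{good}
Let $x\in K\smallsetminus k$ and let $C\subset k$ be finite. The places $P$ that are good for $x$ and have $x(P)\in C$ satisfy
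$$\sum e_P(x)\ge(|C|-4d)\,h(x).$$
In particular, there are at least $(|C|-4d)h_s(x)/d$ of them.
\end{lemma}
\begin{proof}
We may assume that $x=x_0$. Let $[K:k(w)]\le d$, let $K'=k(w,x)$ and let $h'=[K':k(x)]$. By Riemann's inequality \cite[Corollary 3.11.4]{St}, the genus of $K'$ is at most $(d-1)(h'-1)$. As $K'/k(x)$ is separable, the Hurwitz formula bounds the sum of the numbers $e-1$ by $2dh'$, where $e$ runs over its ramification indices. So the indices $e\ge2$ add up to at most $4dh'$, and at least $(|C|-4d)h'$ places of $K'$ above $C$ are unramified. The places of $K$ above any one of them have orders $e_P(x)$ adding up to $[K:K']\le d$, so they are good.
\end{proof}

\section{Frobenius powers uniformly}

The next lemma adapts the argument of Pasten \cite{Pa} to bounded gonality. Consider the formula
$$\Fr(x,y)\colon\quad\bigvee_{j=1}^{\ell-1}\ \bigwedge_{F\in\Scal}\exists c\ \bigl(F(y)=F(x)^jc^\ell\bigr).$$

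\begin{lemma}\label{frob}
In any field of characteristic $p$, $\Fr(x,x^{p^s})$ holds for all $s\ge0$. If $\Fr(x,y)$ holds in $K$ and $x,y$ are not both constant, then $y=x^{p^s}$ for some $s\in\Z$.
\end{lemma}
\begin{proof}
For the first claim take $j\equiv p^s\pmod\ell$.

For the second, suppose that one of $x,y$ is non-constant. The other is a root of at most one $F\in\Scal$, and the remaining polynomials have more than $4d$ roots. By Lemma \ref{good}, for one of them $F(x)$ and $F(y)$ are non-zero and one of the two has an order prime to $\ell$ at some place. Then so does the other. Hence $x$ and $y$ are both non-constant, and for all $F$ and $P$ we have $\ell\mid\ord_PF(x)$ if and only if $\ell\mid\ord_PF(y)$.

By symmetry assume that $h_s(x)\ge h_s(y)$. At least $(N-5d)h_s(x)/d$ places $P$ are good for $x$, are zeros of some $F(x)$, and are not poles of $y$. Such a place is a zero of the corresponding $F(y)$, so $x_0(P)$ and $y_0(P)$ are conjugate elements of $\F_{p^m}$. Thus $P$ is a zero of one of the functions
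$$y_0-x_0^{p^i}\quad(0\le i\le m/2),\qquad x_0-y_0^{p^i}\quad(1\le i\le m/2).$$
There are at most $m+1$ of these, each of height at most $(p^{\lfloor m/2\rfloor}+1)h_s(x)$. By the choice of $N$, one of them is $0$.
\end{proof}

\begin{lemma}\label{sync}
Let $t\in K\smallsetminus k$ and $u=t^{p^s}\in K$, with $s\in\Z$. If $\Fr(v(t)x,v(u)y)$ holds in $K$ for $v=X$, $X+1$ and $X^2+X+1$, then $y=x^{p^s}$.
\end{lemma}
\begin{proof}
The three elements $v(t)$ are linearly independent in $(K^*/k^*)\otimes\Q$. If $x=0$, then all three $v(u)y$ are constant, so $y=0$. Similarly, $y=0$ implies $x=0$. Let $xy\ne0$. For each $v$, either $v(t)x$ is constant, or $v(t)^{p^s}y=(v(t)x)^{p^r}$ for some $r$. If $r=s$ occurs we are done. Otherwise all three $v(t)$ lie in the span of $x$ and $y$, which is impossible.
\end{proof}

We may therefore use \emph{exponent} variables $s$, represented by the elements $u=t^{p^s}$ that satisfy $\Fr(t,u)$. We may use terms $x^{p^s}$, and we may add exponents and test them for equality. In assertions (S), exponents can be negative for the moment; in assertions (C) they are always non-negative. We write
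$$q=p^s,\qquad Q=p^{s'},\qquad \F_{(s)}=\F_{p^{|s|}}.$$
Call $s>0$ \emph{admissible for $\F$} if $\ell-1$ divides $s$ and $\F_q$ is an extension of $\F$ of degree prime to $\ell$. There are arbitrarily large admissible exponents, and they satisfy $q\equiv1\pmod\ell$.

Let $\Con(c)$ be the formula $\exists s\,(s\ne0\wedge c^q=c)$. In $K$ it implies that $c\in k$, and in $\F(t)$ it holds for all $c\in\F$.

Put $v=\prod_{F\in\Scal}F(t)$. Let $\Div(s,s')$ say that $s$ is a non-zero multiple of $\ell-1$ and that $y^{q-1}=v^{Q-1}$ for some $y\ne0$.

\begin{lemma}\label{div}
{\rm(S)} $\Div(s,s')$ implies that $s\mid s'$. {\rm(C)} It holds when $s$ is admissible and $s\mid s'$.
\end{lemma}
\begin{proof}
Taking orders at a zero of $v$ that is good for $t$, we find that $p^{|s|}-1$ divides $e(p^{|s'|}-1)$ for some $1\le e\le d$. So, with $g=\gcd(s,s')$, we have $(p^{|s|}-1)/(p^g-1)\le d$. If $g<|s|$, this quotient exceeds $p^{|s|/2}\ge2^{(\ell-1)/2}>d$. This proves (S). For (C) take $y=v^{(Q-1)/(q-1)}$.
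\end{proof}

Let $\F'$ denote the extension of $\F$ of degree $\ell$.

\begin{lemma}\label{ext}
For each formula $\varphi$ there is a formula $\varphi'$ such that:
{\rm(S)} $\varphi'$ implies $\varphi$;
{\rm(C)} $\varphi'$ holds at each tuple of $\F(t)$ at which $\varphi$ holds in $\F'(t)$.
\end{lemma}
\begin{proof}
Replace the inequations of $\varphi$ by invertibility conditions. Let $\varphi'$ say that $\varphi$ holds in the quotient of the polynomial ring by some monic $\mu(X)$ of degree $\ell$ whose coefficients satisfy $\Con$. This is a formula in the coordinates. For (S), evaluate at a root of $\mu$ in $k$. For (C), take $\mu$ irreducible over $\F$.
\end{proof}

\section{Kummer classes uniformly}

Given exponents $s$ and $s'$, put $(u_1,u_2,u_3,u_4)=(t,t^q,t^Q,t^{qQ})$ and
$$\psi_1(X)=\frac{X-u_1}{X-u_2},\qquad\psi_2(X)=\frac{X-u_3}{X-u_4}.$$
Let $\Kum(y;s,s')$ be the following formula: $\Div(s,s')$ holds, $s'\notin\{0,s,-s\}$, and there are $c\ne0$ and commuting $2\ell\times2\ell$ matrices $U,V$ such that all the $U-u_i$ are invertible and
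$$V^\ell\,\psi_1(U)=\psi_2(U),\qquad y=c^\ell\det\psi_1(U).$$
By Lemma \ref{div}, it implies that $|s'|\ge2|s|\ge2(\ell-1)$. Put
$$\Sigma=\{\infty\}\cup\F_{(s')}\cup\F_{(s'+s)}\cup\F_{(s'-s)}.$$

\begin{proposition}\label{kummer}
\begin{itemize}
\item[\rm(S)] If $\Kum(y;s,s')$ holds, then $y\ne0$, and $\ell\mid\ord_Py$ for every place $P$ such that $t(P)\notin\Sigma$ or $t(P)\in\F_{(s)}$.
\item[\rm(C)] Let $s$ be admissible for $\F$, and let $y\in\F'(t)$ have norm $1$ over $\F(t)$. Then $\Kum(y;s,s')$ holds in $\F'(t)$ for all sufficiently divisible $s'>0$.
\end{itemize}
\end{proposition}
\begin{proof}
(S) Take a composition series of $K^{2\ell}$ as a $K[U,V]$-module. It shows that $\det\psi_1(U)$ is a product of norms $N_{L/K}\psi_1(\xi)$, where $L/K$ is a finite extension, $\xi\in L$ differs from the $u_i$, and $\psi_2(\xi)/\psi_1(\xi)$ is an $\ell$-th power in $L$. As $k$ is algebraically closed, the order of such a norm at $P$ is the sum of the numbers $\nu(\psi_1(\xi))$, over the normalized valuations $\nu$ of $L$ above $P$. Fix such a $\nu$. Since
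$$\nu(\psi_1(\xi))\equiv\nu(\psi_2(\xi))\pmod\ell,$$
it is enough to show that one of the two sides is divisible by $\ell$. Put $a=t(P)$.

\emph{Case 1: $a\notin\Sigma$.} The sets $\{a,a^q\}$ and $\{a^Q,a^{qQ}\}$ are disjoint. We can have $\nu(\psi_1(\xi))\ne0$ only if $\xi$ reduces to an element of the first, and $\nu(\psi_2(\xi))\ne0$ only if it reduces to an element of the second. So one of the two is $0$.

\emph{Case 2: $a\in\F_{(s)}$.} Since $s\mid s'$, all the $u_i$ reduce to $a$. With $e=\nu(t-a)$, the integers $\nu(u_i-a)$ are $e$, $qe$, $Qe$, $qQe$. They are congruent modulo $\ell$, because $\ell-1$ divides $s$ and $s'$. As $|s'|>|s|$, the closed interval with ends $e,qe$ is disjoint from the one with ends $Qe,qQe$. So $\nu(\xi-a)$ lies outside one of them, say the first; the other case is the same. If it lies below, then $\nu(\psi_1(\xi))=0$. If it lies above, then $\nu(\psi_1(\xi))=e-qe\equiv0\pmod\ell$.

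(C) Let $\phi$ act on $\F'(t)$ by raising coefficients to the $q$-th power. It generates the Galois group over $\F(t)$, as $s$ is admissible. By Hilbert's Theorem 90, $y=D(t)/(\phi^{-1}D)(t)$ for some $D\in\F'(X)^*$. Now $D(t^q)=(\phi^{-1}D)(t)^q$ and $q\equiv1\pmod\ell$. Hence, modulo $\ell$-th powers in $\F'(t)^*$,
$$y\equiv D(u_1)/D(u_2).$$
Let $s'>s$ be any multiple of $s$ such that $\F_Q$ contains $\F'$ and the finite zeros and poles of $D$. Consider the smooth projective curve over $\F'(t)$ given by
$$Y^\ell=\psi_2(X)/\psi_1(X).$$
It is totally ramified at four rational points $W_1,\dots,W_4$ above $u_1,\dots,u_4$, and nowhere else, so its genus is $\ell-1$. For $a\in\F_Q\cup\{\infty\}$ we have $\psi_2(a)=\psi_1(a)^Q$. So the curve has the point
$$O_a=\bigl(a,\ \psi_1(a)^{(Q-1)/\ell}\bigr).$$
The divisor $\mathcal D=\sum_a\ord_a(D)\,O_a$ has degree $0$ and is Galois invariant, hence defined over $\F'(t)$. Since $\psi_1(\infty)=1$, the value of $\psi_1$ on $\mathcal D+2\ell O_\infty$ is $D(u_1)/D(u_2)$.

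By Riemann--Roch, the linear system of $\mathcal D+2\ell O_\infty$ has no base points. As $\F'(t)$ is infinite, it contains an effective divisor $\mathcal E=\mathcal D+2\ell O_\infty+\operatorname{div}f$, defined over $\F'(t)$, with no point above $u_1,\dots,u_4$ or $\infty$. We have $\operatorname{div}\psi_1=\ell(W_1-W_2)$, so Weil reciprocity gives
$$\psi_1(\operatorname{div}f)=\bigl(f(W_1)/f(W_2)\bigr)^\ell.$$
Thus $\psi_1(\mathcal E)\equiv y$ modulo $\ell$-th powers. Let $U$ and $V$ be the matrices of multiplication by $X$ and $Y$ on the coordinate ring of the finite scheme $\mathcal E$, which has dimension $2\ell$. They satisfy the required conditions, since $\det\psi_1(U)=\psi_1(\mathcal E)$.
\end{proof}

\section{Heights and integrality uniformly}

\begin{proposition}\label{height}
There is a formula $\Ht_0(x;s')$ such that:
\begin{itemize}
\item[\rm(S)] it implies that $s'\ne0$ and $h(x)\le p^{2|s'|}h(t)$;
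\item[\rm(C)] for each $x\in\F(t)$, it holds for some $s'>0$.
\end{itemize}
\end{proposition}
\begin{proof}
Apply Lemma \ref{ext} to the following formula: there are an exponent $s$, elements $b_1,b_2$, and a monic polynomial $\mu$ of degree $\ell$, with non-zero discriminant and coefficients satisfying $\Con$, such that
$$\Kum(b_1^\ell\mu(x);s,s')\wedge\Kum(b_2^\ell\mu(x+t);s,s').$$

For (C), let $\F'=\F(c)$ and let $\mu$ be the minimal polynomial of $c$ over $\F$. Take $b_1=1/(x-c)$ and $b_2=1/(x+t-c)$. Both arguments of $\Kum$ then have norm $1$.

For (S), write $t=t_0^{p^a}$ with $t_0\notin K^p$. One of $x$ and $x+t$, say $x_1$, is not in $K^{p^{a+1}}$. So $x_1$ is non-constant and $h(x_1)\le p^ah_s(x_1)$. Since $\ell>5d$, Lemma \ref{good} gives at least $h_s(x_1)$ places at which $\mu(x_1)$ has order prime to $\ell$. By Proposition \ref{kummer} they all lie above $\Sigma$. Hence $h_s(x_1)\le|\Sigma|h_s(t)$, and $h(x)\le(|\Sigma|+1)h(t)$. Finally,
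$$|\Sigma|+1\le3p^{|s|+|s'|}+2\le p^{|s|+|s'|+3}\le p^{2|s'|}.\qedhere$$
\end{proof}

\begin{proposition}\label{int}
There is a formula $\Int(x;s)$ such that:
\begin{itemize}
\item[\rm(S)] it implies that $s\ne0$, and that $\ord_Px>-\frac23e_P(t)$ for every place $P$ that is good for $t$ and has $t(P)\in\F_{(s)}^*$;
\item[\rm(C)] it holds if $s$ is admissible for $\F$ and $x\in\F(t)$ has no pole in $\F_q^*$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $\Delta=t^{q-1}-1$. Given elements $\alpha_{ij}$, with $0\le i,j<\ell$, let $A$ be the matrix whose entry in row $i$ and column $i+j$ (modulo $\ell$) is $\alpha_{ij}$ if $i+j<\ell$, and $\Delta\alpha_{ij}$ otherwise. Put
$$S_i=\sum_j\alpha_{ij}^\ell\Delta^j,\qquad S_i'=1+\alpha_{i0}^\ell\Delta.$$
Apply Lemma \ref{ext} to the formula saying that there are $\alpha_{ij}$ such that:
\begin{enumerate}
\item $\det A\ne0$, and both $\det A$ and $\tr A-x^2\Delta$ satisfy $\Con$;
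\item the $S_i$ and $S_i'$ are non-zero, and each of the quotients $S_i/S_0$ and $S_i'/S_0'$ satisfies $\exists s'\,\Kum(\,\cdot\,;s,s')$.
\end{enumerate}

(S) Let $e=\ord_P\Delta$. This is $e_P(t)$ if $s>0$ and $qe_P(t)$ if $s<0$. So $0<e\le e_P(t)$ and $\ell\nmid e$. Let $\delta^\ell=\Delta$, and extend $\ord_P$ to $K(\delta)$. Conjugation by $\operatorname{diag}(1,\delta,\dots,\delta^{\ell-1})$ turns the entries of $A$ into the $\alpha_{ij}\delta^j$.

In row $i$ the least order is attained for exactly one index $j=j_i$, and $\ord_PS_i\equiv j_ie\pmod\ell$. By Condition 2 and Proposition \ref{kummer}, all the $j_i$ are equal. These minimal entries therefore lie in distinct columns, and their product is the only term of least order in the determinant. So the sum of the row minima is $\ord_P\det A=0$.

Next, $\ord_PS_i'$ is congruent modulo $\ell$ to $e$ if $\ord_P\alpha_{i0}<-e/\ell$, and to $0$ if $\ord_P\alpha_{i0}>-e/\ell$. By Condition 2 the same alternative holds for all $i$. The first would make every row minimum negative, so the second holds, and $\ord_P\tr A>-e/\ell$. By Condition 1 we get $2\ord_Px+e>-e/\ell$, which gives $\ord_Px>-\frac23e$.

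(C) Let $\phi$ generate the Galois group of $\F'(t)/\F(t)$. Consider the cyclic algebra $\mathcal A=\bigoplus_{j<\ell}\F'(t)\pi^j$, where $\pi^\ell=\Delta$ and $\pi\alpha=\phi(\alpha)\pi$. The extension $\F'(t)/\F(t)$ is unramified and $\ell$ divides $\deg\Delta$. So $\mathcal A$ splits at every place other than the prime factors of $\Delta$. These factors have degree prime to $\ell$, because $s$ is admissible.

Let $\mu\in\F[X]$ be monic and irreducible of degree $\ell$, and put
$$\chi(X)=\mu(X)-x^2\Delta X^{\ell-1}.$$
Modulo each prime factor of $\Delta$, the polynomial $\chi$ reduces to $\mu$, which stays irreducible. So $L=\F(t)[X]/(\chi)$ is a field of degree $\ell$ in which these primes are inert, and $L$ splits $\mathcal A$ at every place. By the Albert--Brauer--Hasse--Noether theorem, a central simple algebra over a global field that splits at all places is split \cite[\S32]{Re}. Hence $L$ splits $\mathcal A$, and so embeds in $\mathcal A$.

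Let $\sum_j\alpha_j\pi^j$ be the image of $X$, and put $\alpha_{ij}=\phi^i(\alpha_j)$. Then $A$ is the matrix of right multiplication by this element in the basis $(\pi^i)$. Its characteristic polynomial is $\chi$, which gives Condition 1. The elements $S_0$ and $S_0'$ are non-zero, because their non-zero terms have distinct orders at a zero of $\Delta$. Finally $S_i=\phi^iS_0$ and $S_i'=\phi^iS_0'$, so the quotients have norm $1$, and Proposition \ref{kummer} gives Condition 2.
\end{proof}

\section{Multiplication uniformly}

From now on $t=G(z)$, where $z\in K\smallsetminus k$. Let $c\in\{0,1\}$. A place above a root of $G-c$ that is good for $z$ is also good for $t$. As $M\ge8d$, Lemma \ref{good} gives
\begin{equation}\label{half}
\sum_{P\text{ good for }t,\ t(P)=c}e_P(t)\ \ge\ (M-4d)h(z)\ \ge\ \tfrac12h(t).
\end{equation}
Let $\Int_1(x)$ be $\exists s\,\Int(x;s)$, and let $\Int_0(x)$ be the same formula with the parameter $t+1$ in place of $t$. Both hold for all $x\in\F[t]$. In $K$, the formula $\Int_c(x)$ implies that $\ord_Px>-\frac23\ord_P(t-c)$ at each zero of $t-c$ that is good for $t$. Such zeros exist by \eqref{half}.

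In particular, $\Int_0(t^{2(q-1)})$ expresses that $s\ge0$. From now on all exponents are required to be non-negative, and we may use inequalities between them.

\begin{lemma}\label{powers}
There is a formula that holds in $K$ only for elements of $\{t^n\colon n\in\N\}$, and that holds in $\F_p(t)$ for all of them.
\end{lemma}
\begin{proof}
Let $\Pi(x)$ say that there are exponents $r,s,s'$ and an element $y$ such that, with $\Delta=t^{q-1}-1$:
\begin{enumerate}
\item $\Ht_0(x;r)$ holds and $s\ge64dr$;
\item $\Div(s,s')$ holds, $y^{q-1}=t^{Q-1}$, and $\Int_1((y-1)/(t-1))$ holds;
\item $\Int((x-y)/\Delta;s)$ holds.
\end{enumerate}
For $x=t^n$ this holds in $\F_p(t)$. Indeed, choose $r$, then a large admissible $s$, and take $Q=q^n$. The element $y=t^{1+q+\dots+q^{n-1}}$ is congruent to $t^n$ modulo $\Delta$.

Suppose that $\Pi(x)$ holds in $K$, and put $H=p^{2r}$. Then $h(x)\le Hh(t)$ and $q\ge64dH$. By Condition 2, $y=\gamma t^n$ with $n=(Q-1)/(q-1)\in\N$ and $\gamma$ constant, and $\Int_1$ forces $\gamma=1$. By the pigeonhole principle there are integers $1\le j\le5$ and $i$ with
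$$jn\equiv i\pmod{q-1},\qquad|i|\le(q-1)/6.$$
By Condition 3, $x^j-t^i$ has order greater than $\frac13e_P(t)$ at each good place above $\F_q^*$. By Lemma \ref{good}, these orders add up to at least $\frac13(q-1-4d)h(t)$. This exceeds $(5H+q/6)h(t)$, which bounds $h(x^j-t^i)$. So $x^j=t^i$, and $x^{60}$ is an integral power of $t$.

The required formula says of $x'$ that $\Int_0(x')$ holds, and that $x'=x^{60}t^b$ for some $x$ satisfying $\Pi$ and some $0\le b<60$.
\end{proof}

\begin{proposition}\label{arith}
Let $W\subseteq\N^{n+1}$ be recursively enumerable. There is a formula that holds in $K$ only for tuples $(t^{m_1},\dots,t^{m_n})$ with $(p,m_1,\dots,m_n)\in W$, and that holds in $\F_p(t)$ for all such tuples.
\end{proposition}
\begin{proof}
Represent $m\in\N$ by $t^m$. By Lemmas \ref{sync} and \ref{powers} we can express addition, the order, and the map $(s,m)\mapsto p^sm$. Multiplication follows by an argument of Pheidas \cite{Ph87}. We have $m_3=m_1m_2$ if and only if there are powers $b,Q$ of $p$ and $N_1,N_2\in\N$ such that, with $q=b^2$,
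$$m_1,m_2,m_3<b-1,\qquad(q-1)N_1=Q-1,\qquad(q-1)N_2=(Q-1)m_2,$$
$$N_1-m_1\in(q-1)\N,\qquad N_2-m_3\in(q-1)\N.$$
Indeed, these conditions give $N_2=N_1m_2$, so $m_3\equiv m_1m_2\pmod{q-1}$, and both sides are less than $q-1$. Conversely, take $b$ large and $Q=q^{m_1}$.

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, every recursively enumerable relation on $\N$ is Diophantine, so it can now be expressed. Finally, $p$ is the only prime number of the form $p^s$.
\end{proof}

The element $t^{p^s}$ represents both the exponent $s$ and the number $p^s$. So our formulas may now contain recursively enumerable conditions on $p$, on exponents and on natural numbers $m$, as well as terms $t^m$. Let $\Ht(x;H)$ be the formula
$$\exists s'\,\bigl(\Ht_0(x;s')\wedge p^{2s'}\le H\bigr).$$
In $K$ it implies that $h(x)\le Hh(t)$. For each $x\in\F(t)$, it holds in $\F(t)$ for all large $H$.

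\section{Polynomials uniformly}

\begin{lemma}\label{pin}
Let $x\in K$ and $g,f,J\in k[X]$. Suppose that $g\equiv f\pmod J$, that $\deg f\le H$, that $h(x)\le Hh(t)$, and that $r=\deg J>6H+4d$. Put $y=(x-g(t))/J(t)$. Then $x=f(t)$ in each of the following cases:
\begin{enumerate}
\item $J$ has $r$ distinct roots in $\F_q^*$ and $\Int(y;s)$ holds in $K$;
\item $J=X^r$ and $\Int_0(y)$ holds in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, $x-f(t)$ has order greater than $\frac13e_P(t)$ at the good places above the roots of $J$. By Lemma \ref{good} these orders add up to at least $\frac13(r-4d)h(t)$. In the second case its order is at least $(r-1)e_P(t)$ at the good zeros of $t$, and by \eqref{half} the sum is at least $\frac12(r-1)h(t)$. Both sums exceed $2Hh(t)$, which bounds $h(x-f(t))$.
\end{proof}

We reach an arbitrary polynomial from a power of $1-X$ by three reductions.

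\begin{definition}
Let $f\in1+X\F_p[X]$. A \emph{chain for $f$} is a tuple of natural numbers $(s,n,r_1,r_2,r_3,H_1,H_2,H_3)$ with the following properties. The exponent $s$ is admissible for $\F_p$, and $r_1$ and $r_2$ divide $q-1$. Put
$$f_0=(1-X)^{(q^n-1)/(q-1)},\qquad J_1=X^{r_1}-1,\qquad J_2=X^{r_2}-1,\qquad J_3=X^{r_3},$$
and let $f_i$ be the remainder of $f_{i-1}$ modulo $J_i$. Then $f_3=f$, and for $i=1,2,3$ we have $\deg f_i\le H_i$ and $r_i>6H_i+4d$.
\end{definition}

\begin{lemma}\label{chain}
Every $f\in1+X\F_p[X]$ has a chain such that $\Ht(f_i(t);H_i)$ holds in $\F_p(t)$ for $i=1,2,3$.
\end{lemma}
\begin{proof}
We construct $f_3,f_2,f_1$ in this order. As soon as $f_i$ is known, we choose $H_i\ge\deg f_i$ such that $\Ht(f_i(t);H_i)$ holds, and then $r_i>6H_i+4d$ of the form indicated below.

Take $f_3=f$ and any such $r_3$. Matching coefficients one at a time, we find integers $0\le m_i<p$ such that
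$$f_2=\prod_{1\le i<r_3}(1-X^i)^{m_i}\equiv f_3\pmod{X^{r_3}}.$$
By Dirichlet's theorem, we can take for $r_2$ a prime different from $p$ with $r_2\equiv2\pmod\ell$. Let $\lambda\equiv2\pmod\ell$ be an odd prime different from $p$ and $r_2$. Let $c$ be a multiple of $r_2-1$ with $c\ge\ord_\lambda(p^{\lambda-1}-1)$. Then $\lambda^c\equiv1\pmod{r_2}$, so
$$f_1=\prod_{1\le i<r_3}\bigl(1-X^{1+(i-1)\lambda^c}\bigr)^{m_i}\equiv f_2\pmod{X^{r_2}-1}.$$
Take for $r_1$ a power of $\lambda$. By the choice of $c$, the powers of $p$ are dense in a subgroup of $\Z_\lambda^*$ that contains $1+\lambda^c\Z_\lambda$. So $1+(i-1)\lambda^c\equiv p^{j_i}\pmod{r_1}$ for some $j_i\ge0$, and
$$f_1\equiv(1-X)^n\pmod{X^{r_1}-1},\qquad\text{where }n=\sum_im_ip^{j_i}.$$
The exponent $s=(\ell-1)(r_2-1)(\lambda-1)r_1$ is admissible for $\F_p$, and $r_1$ and $r_2$ divide $q-1$. Hence $(1-X)^q\equiv1-X$ modulo $X^{r_1}-1$, and $f_0\equiv(1-X)^n\equiv f_1$. As $\deg f_i<r_i$, the $f_i$ are indeed the successive remainders.
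\end{proof}

For $e\in\N$, let $B_e\in\F_p[X]$ be the polynomial whose coefficients are the digits of $e$ in base $p$.

\begin{proposition}\label{enum}
There is a formula that holds in $K$ only for the pairs $(t^e,B_e(t))$ with $e\in\N$, and that holds in $\F_p(t)$ for all of them.
\end{proposition}
\begin{proof}
Being a chain for $1+XB_e$ is a decidable condition on $p$, $e$ and the tuple. So by Proposition \ref{arith} we can say of $(t^e,x)$ that there are such a chain and elements $y_0,y_1,y_2$ which, with $y_3=1+tx$, satisfy:
\begin{enumerate}
\item $y_0^{q-1}=(1-t)^{q^n-1}$ and $\Int_0((y_0-1)/t)$;
\item $\Ht(y_i;H_i)$ for $i=1,2,3$;
\item $\Int((y_i-y_{i-1})/J_i(t);s)$ for $i=1,2$, and $\Int_0((y_3-y_2)/J_3(t))$.
\end{enumerate}
If $x=B_e(t)$, this holds in $\F_p(t)$ with the chain of Lemma \ref{chain} and $y_i=f_i(t)$. Conversely, suppose that it holds in $K$. By Condition 1, $y_0$ is a constant multiple of $f_0(t)$, and the constant is $1$. Three applications of Lemma \ref{pin} give $y_i=f_i(t)$ for $i=1,2,3$. So $x=B_e(t)$.
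\end{proof}

\begin{proposition}\label{constants}
There is a formula $\Lambda(x,\gamma)$ such that:
\begin{itemize}
\item[\rm(S)] it implies that $\gamma$ is algebraic over $\F_p$ and $x\in\F_p(\gamma)[t]$;
\item[\rm(C)] it holds if $\F=\F_p(\gamma)$, $\gamma\ne0$ and $x\in\F[t]$.
\end{itemize}
\end{proposition}
\begin{proof}
The formula says that there are $r,H,e\in\N$ and exponents $s,s'>0$ such that:
\begin{enumerate}
\item $r>6H+4d$, the number $r(Q-1)$ divides $q-1$, and each monomial of $B_e$ has degree congruent modulo $r$ to one of $0,\dots,H$;
\item $\gamma^{Q-1}=1$;
\item $\Ht(x;H)$ and $\Int((x-B_e(t))/(t^r-\gamma);s)$ hold.
\end{enumerate}

(S) The polynomial $X^r-\gamma$ has $r$ distinct roots in $\F_q^*$. The remainder of $B_e$ modulo it lies in $\F_p(\gamma)[X]$ and has degree at most $H$. Now apply Lemma \ref{pin}.

(C) Write $x=\sum c_{ij}\gamma^it^j$ with $c_{ij}\in\F_p$ and $j\le H$, where $H$ is so large that $\Ht(x;H)$ holds. Let $Q=|\F|$, and let $r\equiv2\pmod\ell$ be a prime greater than $Q$ and $6H+4d$. Take $B_e=\sum c_{ij}X^{ri+j}$ and $s=(\ell-1)(r-1)s'$. This $s$ is admissible for $\F$, and the coprime numbers $r$ and $Q-1$ both divide $q-1$.
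\end{proof}

\section{Subrings and uniform encodings}\label{rings}

To pass from fields to subrings, we must express that a denominator is non-zero without using a negation. General results on this question are in Moret-Bailly \cite{MB}; we need a uniform statement for polynomials only.

\begin{lemma}\label{nonzero}
There is a positive existential $\Lcal_z$-formula $\theta(b)$ that holds in $\F[z]$ for all $b\ne0$, and that fails in $K$ for $b=0$.
\end{lemma}
\begin{proof}
Let $I$ run over the subsets of $\Scal$ with $4d+1$ elements. The formula says that there is a factorization $b=\prod_Ib_I$ such that, for each $I$ and all $F,F_1\in I$, the element $b_I$ divides $F(z)-F_1(z)c^\ell$ for some $c$.

If $b=0$ in $K$, then some $b_I$ is $0$, so all the quotients $F(z)/F_1(z)$ with $F,F_1\in I$ are $\ell$-th powers. This is impossible at a good zero of one of the $F(z)$, which exists by Lemma \ref{good}.

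Let $b\in\F[z]$ be non-zero, and let $\pi^j$ be a prime power exactly dividing $b$. At least $\ell(4d+1)$ members of $\Scal$ are units modulo $\pi^j$. Since $\ell\ne p$, these units form at most $\ell$ classes modulo $\ell$-th powers. So some $I$ lies in a single class, and we put $\pi^j$ into $b_I$. The leading coefficient of $b$ goes into any $b_I$. The Chinese remainder theorem gives the elements $c$.
\end{proof}

Given a formula $\varphi$, replace its inequations by invertibility conditions. Then replace each quantified variable by a fraction $a/b$ subject to $\theta(b)$, and clear denominators. The result $\varphi^*$ is a positive existential $\Lcal_z$-formula. For $R\in\Omega_d$ contained in $K$, it has two properties:
\begin{itemize}
\item if $\varphi^*$ holds in $R$ at some tuple, then $\varphi$ holds in $K$ at that tuple;
\item if $\F\subseteq R$ and $\varphi$ holds in $\F(z)$ at a tuple whose entries lie in $R$, then $\varphi^*$ holds in $R$ at that tuple.
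\end{itemize}
Note also that $\F[z]=\bigoplus_{j<M}z^j\,\F[t]$, since $t=G(z)$.

\begin{proof}[Proof of Theorem \ref{main}]
Item 2 implies Item 1, by searching for witnesses in $R=\F_p(z)$.

Assume Item 1. Each element of $\F_p(z)$ is a quotient of two sums of the form $\sum_{j<M}z^jB_{e_j}(t)$. The condition on $p$ and the indices $e_j$ that $n$ such quotients are defined and form a tuple of $X_p$ is recursively enumerable. Propositions \ref{arith} and \ref{enum} therefore give a formula $\varphi$ that holds in $K$ only for tuples of $X_p$, and that holds in $\F_p(z)$ for all of them. Then $\varphi^*$ defines $X_p\cap R^n$ in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
By Proposition \ref{constants}, the ring $R_0[z]$ is defined by
$$\exists\gamma,x_0,\dots,x_{M-1}\Bigl(x=\sum_{j<M}z^jx_j\ \wedge\ \bigwedge_{j<M}\Lambda^*(x_j,\gamma)\Bigr).$$
If $F$ is algebraic over $\F_p$ and $R=F(z)$, then $R_0=F$. An element $x$ is regular at $0$ if and only if $x(1+zb)=a$ for some $a,b\in F[z]$.
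\end{proof}

\begin{proof}[Proof of Theorem \ref{encode}]
By Theorem \ref{main}, fixed positive existential formulas define the sets
$$\{z^n\colon n\in\N\}\qquad\text{and}\qquad\{(z^m,z^n,z^{mn})\colon m,n\in\N\}$$
throughout $\Omega_d$. Addition of exponents is multiplication in the ring. So a positive existential sentence of arithmetic translates effectively into a positive existential $\Lcal_z$-sentence $\varphi(z)$ with the same truth value in every $R\in\Omega_d$. Every non-constant element of $R$ is an allowed choice of $z$, so $\exists z\,(T(z)\wedge\varphi(z))$ is an encoding over $\Lcal_T$.

Now fix $p$. A positive existential $\Lcal_z$-sentence holds in some member of $\bigcup_d\Omega_d$ of characteristic $p$ if and only if it holds in the algebraic closure of $\F_p(z)$. Indeed, one direction is the Nullstellensatz, and for the other the witnesses lie in a finite extension of $\overline\F_p(z)$. This condition is decidable. A uniform encoding would therefore solve Hilbert's tenth problem, contrary to \cite{Ma}.
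\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On the sentences produced by Theorem \ref{encode}, each of the listed problems has the same answer as the original sentence of arithmetic, so it is undecidable by \cite{Ma}. The sets of primes in question are clearly recursively enumerable. Conversely, given a recursively enumerable set $W$ of primes, put $X_p=\{0\}$ for $p\in W$ and $X_p=\varnothing$ otherwise. Apply Theorem \ref{main}, and evaluate the resulting formula at $0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHP} L. Berger, C. Hall, R. Pannekoek, J. Park, R. Pries, S. Sharif, A. Silverberg and D. Ulmer, \emph{Explicit arithmetic of Jacobians of generalized Legendre curves over global function fields}, arXiv:1505.00021.

\bibitem{Da} N. Daans, \emph{Decidability of polynomial equations over function fields in positive characteristic}, arXiv:2509.02290.

\bibitem{De} J. Demeyer, \emph{Recursively enumerable sets of polynomials over a finite field are Diophantine}, Invent. Math. 170 (2007), 655--670.

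\bibitem{Di} P. Dittmann, \emph{Irreducibility of polynomials over global fields is diophantine}, Compos. Math. 154 (2018), 761--772.

\bibitem{ES} K. Eisentr\"ager and A. Shlapentokh, \emph{Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field}, J. Eur. Math. Soc. 19 (2017), 2103--2138.

\bibitem{Fe} A. Fehm, \emph{Existential definability in $\F_p(t)$}, arXiv:2612.11560.

\bibitem{Ma} Y. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{MB} L. Moret-Bailly, \emph{Sur la d\'efinissabilit\'e existentielle de la non-nullit\'e dans les anneaux}, Algebra Number Theory 1 (2007), 331--346.

\bibitem{Pa} H. Pasten, \emph{Definability of Frobenius orbits and a result on rational distance sets}, Monatsh. Math. 182 (2017), 99--126.

\bibitem{PPV0} H. Pasten, T. Pheidas and X. Vidaux, \emph{Uniform definability and undecidability in classes of structures}, arXiv:1012.0960.

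\bibitem{PPV} H. Pasten, T. Pheidas and X. Vidaux, \emph{Uniform existential interpretation of arithmetic in rings of functions of positive characteristic}, Invent. Math. 196 (2014), 453--484.

\bibitem{PV} H. Pasten and X. Vidaux, \emph{Diophantine sets over global function fields}, arXiv:2611.31218.

\bibitem{Ph87} T. Pheidas, \emph{An undecidability result for power series rings of positive characteristic}, Proc. Amer. Math. Soc. 99 (1987), 364--366.

\bibitem{Ph91} T. Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. 103 (1991), 1--8.

\bibitem{Po} B. Poonen, \emph{Characterizing integers among rational numbers with a universal-existential formula}, Amer. J. Math. 131 (2009), 675--682.

\bibitem{Re} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem{St} H. Stichtenoth, \emph{Algebraic function fields and codes}, second edition, Springer, 2009.

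\bibitem{Ul} D. Ulmer, \emph{Explicit points on the Legendre curve}, J. Number Theory 136 (2014), 165--194.

\bibitem{Vi} C. Videla, \emph{Hilbert's tenth problem for rational function fields in characteristic $2$}, Proc. Amer. Math. Soc. 120 (1994), 249--253.

\end{thebibliography}

\end{document}
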